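\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Sph{\mathbb S}
\def\na{\nabla}
\def\p{\partial}
\def\ep{\epsilon}
\def\de{\delta}
\def\De{\Delta}
\def\La{\Lambda}
\def\Om{\Omega}
\def\Si{\Sigma}
\def\cH{\mathcal H}
\def\cS{\mathcal S}
\def\cO{\mathcal O}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cQ{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Singularities of monotone flows with forcing]
{Singularities of monotone mean curvature flows with forcing in smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let hypersurfaces of a Riemannian manifold of any dimension move monotonically, in the level set sense, with speed $H+f(x,\nu)$, where $f$ is an arbitrary smooth function. We prove that every singularity either has convex type or is a collision of two smooth sheets, and that a collision at $x$ with normal $e$ can occur if and only if $f(x,e)+f(x,-e)>0$. Hence all singularities of all such flows have convex type exactly when the even part of $f$ is nonpositive. Convex type had been proved for $f=0$ and announced for $f$ linear in $\nu$.
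\end{abstract}
\maketitle

\section{Introduction}

A mean convex hypersurface moves in one direction under mean curvature flow, and this strongly restricts its singularities. Following White, a singular point $x$ of a flow $M_t$ in an $n$-dimensional manifold $\Si$ is said to have \emph{convex type} if
\begin{enumerate}
\item every tangent flow at $x$ is a shrinking cylinder $\Sph^m\times\R^{n-1-m}$, $m\ge1$, of multiplicity one;
\item $\liminf\kappa_1/H\ge0$ along every sequence of regular points tending to $x$.
\end{enumerate}
Here $\kappa_1$ is the smallest principal curvature and $H$ is the mean curvature.

Huisken-Sinestrari \cite{HS} proved the convexity estimate up to the first singular time. White \cite{W00,W03,W15} obtained convex type at all times, in Euclidean space and in manifolds with $n\le7$; see also Haslhofer-Kleiner \cite{HK}. Ding \cite{D} treated manifolds of any dimension, provided the limit of the flow as $t\to\infty$ is smooth. Haslhofer-Hershkovits \cite{HH} removed that condition, which settled the question for mean curvature flow of compact mean convex domains. For such flows in $\R^n$, Colding-Minicozzi \cite{CM16} showed that the arrival time is twice differentiable with bounded Hessian.

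Motion in one direction is preserved by every flow of the form
\begin{equation}\label{flow}
\p_tX=-V\nu,\qquad V=H+f(X,\nu),
\end{equation}
where $\nu$ is the outer unit normal, $H=\dv\nu$, and $f$ is a smooth function on the unit tangent bundle of $\Si$. For $f=\langle Y,\nu\rangle$ with $Y$ a vector field, Hershkovits-White \cite[\S3]{HW} stated that the singularities have convex type, referring for the proof to a work in preparation. For null mean curvature flow, where $f$ is the trace of a symmetric tensor over $\nu^\perp$, Bourni-Moore \cite{BM} constructed weak solutions but left aside the classification of singularities. Convex type cannot hold for every $f$: if $f=1$, the two faces of a slab in $\R^n$ meet in finite time. In this paper we show that a meeting of two sheets is the only new singularity, and we determine exactly where it can happen.

Let $(\Si,\sigma)$ be a smooth Riemannian manifold of dimension $n\ge2$. By a \emph{monotone flow} in an open set $\Om\subset\Si$ we mean the level sets $M_t=\{v=t\}$ of a continuous viscosity solution \cite{CGG,ES} of
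\begin{equation}\label{arr}
-|Dv|\dv\left(\frac{Dv}{|Dv|}\right)+|Dv|\,f\left(x,-\frac{Dv}{|Dv|}\right)=1\qquad\text{in }\Om.
\end{equation}
We put $K_t=\{v\ge t\}$. A point is \emph{regular} if $v$ is smooth near it with $Dv\ne0$, and \emph{singular} otherwise. A tangent flow at $x$ is a limit of the measures $\cH^{n-1}\llcorner M_t\,dt$ under parabolic dilations about $(x,v(x))$. Every compact smooth domain with $H+f>0$ on its boundary generates a unique monotone flow for all $t>0$ (see Section 2). For $f=0$ this is the flow considered in \cite{D,HH}.

\begin{theorem}\label{main}
Let $f$ be any smooth function on the unit tangent bundle of $\Si$, and let $M_t$ be a monotone flow. Then $v$ is locally Lipschitz, and each singular point $x$ is of one of the following two kinds.
\begin{enumerate}
\item[(a)] The point $x$ has convex type, and $v$ is $C^{1,1}$ near $x$.
\item[(b)] The point $x$ is a \emph{collision}: the tangent flow at $x$ is unique, equals a hyperplane $e^\perp$, $|e|=1$, with multiplicity two at negative times, and is empty at positive times. In this case $M_{v(x)-r^2}\cap B_r(x)$ consists of two smooth sheets whose curvature stays bounded as $r\to0$, the function $v$ is not differentiable at $x$, and
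\begin{equation}\label{crit}
f(x,e)+f(x,-e)>0.
\end{equation}
\end{enumerate}
Conversely, if a unit vector $e\in T_x\Si$ satisfies \eqref{crit}, then some compact smooth domain with $H+f>0$ on its boundary generates a flow having a collision at $x$ with normal $e$.
\end{theorem}

When $f$ is odd in $\nu$, case (b) is impossible. This gives the convex type theorems of \cite{D,HH} and the one stated in \cite{HW}. More generally, we get a necessary and sufficient condition on $f$ for all singularities to have convex type (Corollary \ref{cor}), and a classification of the singularities of monotone null mean curvature flow. The theorem is local, so it assumes nothing about an initial hypersurface, the limit as $t\to\infty$, or the completeness of $\Si$.

As in \cite{W15,D,HH}, we approximate the flow by the translating solitons of elliptic regularization \cite{ES,I}. Those papers bound the ratio of the principal curvatures to $H$ and then appeal to the structure theory of \cite{W00,W03,HK}. That theory excludes double planes, so it is not available here. In Section 2 we prove interior estimates for the solitons which allow collapsing. In Section 3 we study their blow-up limits, adapting White's ideas of one-sided minimization and sheeting \cite{W00}. In Section 4 we derive \eqref{crit} from the equation for the gap between the two sheets.

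\section{Translating solitons for the forced flow}

Let $z$ be the last coordinate of $\Si\times\R$. We extend $f$ to unit vectors $(\xi,\tau)$ of $\Si\times\R$ as $\chi(\tau)f(x,\xi/|\xi|)$, where $\chi$ is smooth, $\chi=1$ near $0$, and $\chi=0$ for $|\tau|\ge\frac12$. We always work over a compact subset of $\Si$. The symbols $C$, $c$ denote positive constants which may change from line to line.

Consider a smooth solution of \eqref{flow} in $\Si\times\R$, with second fundamental form $A=\na\nu=(h_{ij})$. Let $b$ be the gradient of $f$ in the variable $\nu$. It is a bounded tangent field. Set
$$\Box=\p_t-\De,\qquad L=\Box-\na_b.$$
Simons' identity reads
\begin{equation}\label{simons}
\na_{(i}\na_{j)}h_{kl}-\na_{(k}\na_{l)}h_{ij}=\mathcal T_{ijkl}+O(1+|A|),\qquad \mathcal T=A\otimes A^2-A^2\otimes A.
\end{equation}
We have $\p_t\nu=\na V$ and $\p_tA=\na^2V+VA^2+O(|V|)$. By the Codazzi equation, $\na^2f=\na_bA+O(1+|A|^2)$. With the trace of \eqref{simons}, these give
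\begin{equation}\label{evol}
LV=\big(|A|^2+Ric(\nu,\nu)-D_\nu f\big)V,\qquad LA=|A|^2A+O(1+|A|^2),
\end{equation}
where $Df$ is the derivative in the base point. Fix a bound $\La\ge1$ for $2|f|$ and $|Ric(\nu,\nu)-D_\nu f|$.

We also use the improved Kato inequality. If $A/|A|$ lies in a fixed compact set of matrices of rank at least two, then
\begin{equation}\label{kato}
|\na A|^2-|\na|A||^2\ge c|\na A|^2-C.
\end{equation}
Indeed, $\na A$ is totally symmetric up to a bounded error. A nonzero tensor $\xi\otimes A$ is totally symmetric only if $A$ has rank one, so \eqref{kato} follows by compactness.

For a function $u$ on a domain of $\Si$ and $\ep>0$, put $W=\sqrt{\ep^2+|Du|^2}$. The graph of $u/\ep$ has upward normal $\nu=(-Du,\ep)/W$, and
$$\cQ_\ep u:=-\Big(\sigma^{ij}-\frac{u^iu^j}{W^2}\Big)u_{i,j}+Wf(x,\nu)=W(H+f).$$
Note that $|Wf|\le\La|Du|$. If $\cQ_\ep u=1$, the translates $\{u(x)-\ep z=t\}$ solve \eqref{flow} with $V=1/W$.

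We begin with comparison and existence. Let $\Om_0$ be a compact domain with smooth boundary.

\begin{lemma}\label{comp}
Let $v_1,v_2\in C(\Om_0)$, and suppose that $v_i$ solves \eqref{arr} at the interior points where $v_i<T$. If $v_1\le v_2$ on $\p\Om_0$, then $\min\{v_1,T\}\le v_2$.
\end{lemma}
\begin{proof}
Adding a constant, assume that $v_1,v_2,T$ are positive. Let $0<\theta<1$ and $0<T'<T$. By the invariance of the level set operator under relabeling, $w=\theta\min\{v_1,T'\}$ is a subsolution of \eqref{arr} with right side $\theta$. Suppose $\max(w-v_2)>0$, and let $(x,y)$ maximize $w(x)-v_2(y)-\alpha d(x,y)^4$. For large $\alpha$ both points are interior and $v_2(y)<T$, and $\alpha d^4\to0$ as $\alpha\to\infty$. We have $x\ne y$, because a function with zero gradient and Hessian cannot touch $v_2$ from below.

The theorem of sums \cite{CIL} gives jets at $x$ and $y$ whose gradients have length $4\alpha d^3$ and correspond under parallel transport. The Hessian of $d^4$ on pairs of parallel unit vectors is at most $Cd^4$. Subtracting the two viscosity inequalities gives $1-\theta\le C\alpha d^4$, a contradiction. Now let $\theta\to1$ and $T'\to T$.
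\end{proof}

Like Ding \cite{D}, we cut off the soliton equation at large heights. Fix a smooth nondecreasing $\psi$ with $\psi(0)=0$, $\psi=1$ on $[1,\infty)$, and $\psi'\ge4\La$ where $0\le\psi\le\frac12$.

\begin{lemma}\label{exist}
Assume one of the following:
\begin{enumerate}
\item[(i)] $\Om_0$ is a sufficiently small geodesic ball, $\varphi\ge0$ is any smooth function on $\Om_0$, and $a=\max\varphi+2$;
\item[(ii)] $H+f>0$ on $\p\Om_0$, $\varphi=0$, and $a>1$.
\end{enumerate}
Then for small $\ep$ there is a smooth solution of $\cQ_\ep u=\psi(a-u)$ with $u=\varphi$ on $\p\Om_0$, whose $C^1$ norm is bounded independently of $\ep$. In case \textup{(i)} it solves $\cQ_\ep u=1$.
\end{lemma}
\begin{proof}
For $\theta\in[0,1]$ consider $\cQ_\ep u=\psi(\theta a-u)$ with boundary values $\theta\varphi$. At $\theta=0$ it is solved by $u=0$. The linearization is invertible since $\psi'\ge0$. By the continuity method \cite{GT}, it suffices to bound $u$ and $Du$ uniformly. The maximum principle gives $0\le u\le\theta a$, and so $0\le\cQ_\ep u\le1$.

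In case (i), let $R$ be the radius, $d$ the distance to the center, and $\Phi=R^2-d^2$. Take $R$ so small that $D^2\Phi\le-\sigma$ and $4\La R\le1$. For large $M$,
$$\cQ_\ep(\theta\varphi+M\Phi)\ge M/2-C>1,\qquad \cQ_\ep(\theta\varphi-M\Phi)\le -M/2+C<0.$$
Hence $|u-\theta\varphi|\le M\Phi$. Likewise $u\le\max\varphi+3\Phi\le a-1$, which proves the last assertion. In case (ii), let $d$ be the distance to $\p\Om_0$. On a fixed collar $\{d\le d_0\}$ we have $\cQ_\ep(Md)>1$ for large $M$. If also $Md_0\ge a$, then $u\le Md$ there. In both cases $Du$ is bounded on $\p\Om_0$.

On the graph of $u/\ep$ let $\mathcal L=-\De-\na_b+\ep^{-1}\psi\na_{\na z}$ and $\phi=1/W$. Inserting $H=\psi\phi-f$ in the Jacobi equation for $\langle\nu,\p_z\rangle=\ep\phi$, and using $\De z=-\ep\phi H$, we get
$$\mathcal L\phi=\big(|A|^2+Ric(\nu,\nu)-D_\nu f+\psi'|\na z|^2\big)\phi,\qquad \mathcal Lu=\psi+O(\ep).$$
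Suppose $\log\phi+4\La u$ has an interior minimum at a point where $\phi\le1$. There $|\na z|^2=1-\ep^2\phi^2\ge\frac12$, so
$$0\ge-\La+\tfrac12\psi'+4\La\psi-C\ep\ge\La-C\ep.$$
This fails for small $\ep$. Hence $\phi$ has a uniform positive lower bound.
\end{proof}

As $\ep\to0$, a subsequence converges uniformly to a function which solves \eqref{arr} where it is less than $a-1$. In case (ii), Lemma \ref{comp} lets us send $a\to\infty$. We obtain a unique continuous $v:\Om_0\to[0,\infty]$ which vanishes on $\p\Om_0$ and solves \eqref{arr} where it is finite. This is the flow generated by $\Om_0$. By Lemma \ref{comp} it agrees with the classical flow while the latter is smooth and embedded.

Now let $v$ be any solution of \eqref{arr}, and let $B$ be a small ball with $\overline B\subset\Om$. Adding a constant, assume $v>0$ on $\overline B$. Approximate $v|_{\p B}$ by smooth data and apply case (i) and Lemma \ref{comp}. We find $\ep_k\to0$ and smooth $u_k$ with $\cQ_{\ep_k}u_k=1$ and $u_k\to v$ uniformly on $B$. Put
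$$U_k=u_k(x)-\ep_kz,\qquad E^k_t=\{U_k\ge t\},\qquad N^k_t=\{U_k=t\}.$$
We often omit $k$. All constants below are independent of $k$, but may depend on a compact subset of $B$.

The normals of the $N_t$ form a unit field with $\dv\nu=V-f\ge-\La$. For an open set $G\Subset B\times\R$ with $\cH^n(\p G)<\infty$, the divergence theorem on $G\setminus E_t$ gives the one-sided minimization inequality (compare \cite{W00,BM})
\begin{equation}\label{oneside}
\cH^n(N_t\cap G)\le\cH^n(\p G\setminus\operatorname{int}E_t)+\La\operatorname{vol}(G).
\end{equation}
In particular the area ratios of $N_t$ are locally bounded.

After an isometric embedding in Euclidean space, $N_t$ moves by its mean curvature vector $\vec H$ plus a bounded normal vector. Let $\varrho$ be the $n$-dimensional backward heat kernel with pole $(X',t')$. For $F\ge0$ of compact support, Huisken's formula \cite{Hu} (see \cite[\S11]{W97}) gives
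\begin{equation}\label{mono}
\frac d{dt}\int F\varrho\le\int(\Box F+CF)\varrho-\frac12\int F\Big|\vec H+\frac{(X-X')^\perp}{2(t'-t)}\Big|^2\varrho.
\end{equation}
It implies a mean value inequality. If $F\ge0$ is locally Lipschitz and $\Box F\le g$ weakly, then for spacetime domains $Y\Subset Y'$,
\begin{equation}\label{mean}
\sup_YF\le C\iint_{Y'}(1+|H|)F+C\|g\|_{L^{n+2}(Y')}.
\end{equation}
To see this, apply \eqref{mono} to $F\zeta$ for a cutoff $\zeta$ equal to $1$ near $\overline Y$, and integrate the term $\langle\na F,\na\zeta\rangle\varrho$ by parts. The term $g\varrho$ is handled by H\"older's inequality, since the area ratio bound controls $\varrho$ in $L^{(n+2)/(n+1)}$.

The next proof borrows two devices from the theory of graphs: the use of a logarithm in \cite{BDM}, and the subtraction of a constant in \cite{EH}.

\begin{lemma}\label{pinch}
Over each compact subset of $B$ there are $\de,C_0>0$ with $V\ge2\de$ and $|A|\le C_0V$.
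\end{lemma}
\begin{proof}
Let $w=\max\{-\log V,0\}$. By \eqref{evol}, $\Box w\le C-\frac12|\na w|^2$ weakly. Where $w>0$ we have $Vw\le1$ and $|H|\le C$. So for a cutoff $\zeta$ on $B\times\R$,
$$\frac d{dt}\int_{N_t}w\zeta^2\le\int_{N_t\cap\spt\zeta}\Big(C-\frac12\zeta^2|\na w|^2-2\zeta\langle\na\zeta,\na w\rangle\Big)\le C.$$
The $U_k$ are uniformly bounded on $\spt\zeta$, so $N_t$ meets $\spt\zeta$ only during a fixed time interval. Thus $\int_{N_t}w\zeta^2\le C$ for all $t$, and \eqref{mean} bounds $w$ locally.

Now let $0\le\zeta\le1$ be a cutoff on $B$, supported where $V\ge2\de$. The function $F=\zeta|A|/(V-\de)$ depends only on $x$, so it attains a maximum. If $|A|/V$ is bounded there by a fixed constant, we are done. Otherwise $|A|\ge1$ and $|H|\le|A|/2$, so \eqref{kato} applies. By \eqref{evol},
\begin{align*}
L\log|A|&\le|A|^2+C|A|+(1-c)|\na\log|A||^2,\\
L\log(V-\de)&\ge|A|^2+\de|A|^2/V-2\La+|\na\log(V-\de)|^2.
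\end{align*}
Also $L\log\zeta\le C\zeta^{-2}$. At the maximum $\na\log|A|=\na\log(V-\de)-\na\log\zeta$, and therefore
$$0\le L\log F\le C|A|+C\zeta^{-2}-\de|A|^2/V.$$
Since $|A|/V$ is large, this gives $\zeta^2|A|^2/V\le C$. Hence $F\le C$.
\end{proof}

Since $|Du_k|\le1/V$, the function $v$ is locally Lipschitz. Moreover
\begin{equation}\label{meas}
\cH^n\llcorner N^k_t\,dt\ \to\ \cH^n\llcorner(M_t\times\R)\,dt\qquad\text{as Radon measures}.
\end{equation}
Indeed, $-\dv(Du_k/W_k)\ge-\La$, so this divergence is bounded in $L^1_{loc}$. Hence $\int\zeta\langle D(u_k-v),Du_k/W_k\rangle\to0$ for every cutoff $\zeta\ge0$, which gives $\limsup\int\zeta W_k\le\int\zeta|Dv|$. By lower semicontinuity $W_k\,dx\to|Dv|\,dx$, and \eqref{meas} follows from the coarea formula.

Next we prove a convexity estimate. The method is that of Huisken-Sinestrari \cite{HS}, with Langford's form of the Poincar\'e inequality \cite{L17}. For unforced Euclidean flows, local versions are due to Langford \cite{L23} and Cheng \cite{Ch}.

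\begin{lemma}\label{convex}
For each $\eta>0$, over each compact subset of $B$ we have $\kappa_1\ge-\eta V-C_\eta$.
\end{lemma}
\begin{proof}
Let $\lambda(A)=(\sum_i\min\{\kappa_i,0\}^4)^{1/4}$. This function is convex, homogeneous of degree one, and $C^2$ where it is positive. Work over a compact set on which Lemma \ref{pinch} holds, and put
$$P=\lambda(A)+\eta C_0^{-1}|A|-2\eta V-2C_0\La,\qquad q=P_+/V,\qquad J=|\na A|/V.$$
Then $q$ is bounded and $|\na V|\le CV(J+1)$. Where $P\ge0$ we have $\lambda(A)\ge\eta V$ and $V\ge2\La$, and so $H\ge V/2$. Thus $A/V$ lies in a compact set of indefinite matrices. So \eqref{kato} holds there, and
\begin{equation}\label{Tlow}
|\mathcal T|^2=\sum_{i,j}\kappa_i^2\kappa_j^2(\kappa_i-\kappa_j)^2\ge cV^6.
\end{equation}
By \eqref{evol}, \eqref{kato} and the convexity of $\lambda$,
$$LP\le|A|^2P+CV^2-cVJ^2\qquad\text{on }\{P>0\}.$$

Fix $m\ge1$, and let $p\ge2m$ be large. Put $\gamma=m/p$, $w=V^\gamma q$ and $y=w^{p/2}$, so that $y^2=V^mq^p$. Constants without a prime will not depend on $m$ or $p$. Since $LV^{1-\gamma}\ge(1-\gamma)(|A|^2-\La)V^{1-\gamma}$, on $\{P>0\}$ we have
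$$\Box w\le C\gamma V^2w-cJ^2w+C(J+1)|\na w|+CV^{1+\gamma}.$$
By Young's inequality, $CpV^{1+\gamma}w^{p-1}\le V^2w^p+C'$. Hence for large $p$,
\begin{equation}\label{ysq}
\Box y^2\le-2|\na y|^2-cpJ^2y^2+CmV^2y^2+C'.
\end{equation}
Let $0\le\zeta\le1$ be a spacetime cutoff, $l\ge m+1$, and $\xi=y\zeta^l$. Multiply \eqref{ysq} by $\zeta^{2l}$ and integrate. Along the flow $|\p_t\zeta|\le CV$, and the area element decreases where $y>0$. We get
\begin{equation}\label{energy}
\iint\big(|\na\xi|^2+pJ^2\xi^2\big)\le Cm\iint V^2\xi^2+C'+C'\iint y^2\zeta^{2l-2}.
\end{equation}
On the other hand, contract \eqref{simons} with $\xi^2V^{-4}\mathcal T$ and integrate by parts. By \eqref{Tlow},
$$\int V^2\xi^2\le C\int\big(J\xi|\na\xi|+J^2\xi^2+\xi^2\big)\le\frac C{\sqrt p}\int\big(|\na\xi|^2+pJ^2\xi^2\big)+C\int\xi^2.$$
If $p$ is large in terms of $m$, this and \eqref{energy} give
$$\iint V^2y^2\zeta^{2l}\le C'+C'\iint y^2\zeta^{2l-2}.$$
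The part of the last integral where $V^2\zeta^2\ge2C'$ can be absorbed on the left. On the remaining part, $y^2\zeta^{2l-2}\le(V\zeta)^mq^p$ is bounded. So for every $m$ and every sufficiently large $p$, the integral $\iint V^mq^p$ is locally bounded independently of $k$.

Choose $p$ for which this holds with $m=3(n+2)$. Then \eqref{ysq}, taken with $m=1$, bounds $\Box(Vq^p)$ from above by $CV^3q^p+C'$, which is bounded in $L^{n+2}_{loc}$. By \eqref{mean}, $Vq^p$ is locally bounded. Hence $P\le C'V^{1-1/p}\le\eta V+C_\eta$, and $-\kappa_1\le\lambda(A)\le3\eta V+C_\eta$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\section{Limit flows of the translating solitons}

Fix $x\in B$ and the spacetime point $X_0=(x,0,v(x))$. Take $k_j\to\infty$, $r_j\to0$ and spacetime points $X_j\to X_0$. In normal coordinates at $(x,0)$, dilate $N^{k_j}_t$ and $E^{k_j}_t$ parabolically by $1/r_j$ about $X_j$. Call the results $\tilde N^j_s$ and $\tilde E^j_s$. Their forcing terms are $O(r_j)$. By Lemmas \ref{pinch} and \ref{convex}, they satisfy
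\begin{equation}\label{resc}
|A|\le C_0H+o(1),\qquad \kappa_1\ge-\eta H-o(1)\quad\text{for each }\eta>0.
\end{equation}

We use the following standard facts \cite{Br,I,W97}. A subsequence converges to an integral Brakke flow $(\mu_s)_{s\in\R}$ in $\R^{n+1}$ with bounded area ratios. If it is nonzero we call it a \emph{limit flow}. The spacetime tracks converge locally in the Hausdorff sense to its support $\cS$, and the Gaussian density is at least $1$ on $\cS$. A flow whose Gaussian ratios about a point are constant is backwardly self-similar about that point. This applies to tangent flows and to blow-downs of limit flows. By a diagonal argument, both are again limit flows.

Along a further subsequence, the complement of $\cS$ splits into two open sets. Compact subsets of the \emph{inside} $\cO$ eventually lie in the regions $\tilde E^j$, and compact subsets of the \emph{outside} eventually miss them. We write $\cS_s$ and $\cO_s$ for the time slices. As $s$ increases, the inside decreases and the outside increases. For bounded open $G$ with $\cH^n(\p G)<\infty$, inequality \eqref{oneside} gives
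\begin{equation}\label{limone}
\mu_s(G)\le\cH^n(\p G\setminus\cO_s).
\end{equation}

Points of density $1$ are called \emph{regular}. By White's local regularity theorem with forcing \cite{W05}, the convergence is smooth and one-sheeted in a spacetime neighborhood of such a point. (Its proof, by rescaling at points of almost maximal curvature, is unaffected by the dependence of $f$ on the orientation.) In particular, $\cO$ lies on exactly one side of $\cS$ there.

\begin{lemma}\label{components}
Every component $\cC$ of $\cO_s$ is convex.
\end{lemma}
\begin{proof}
Suppose not. The pairs of points joined by a segment in $\cC$ form a nonempty proper open subset of the connected set $\cC\times\cC$. Near its relative boundary we find a segment in $\cC$, with arclength $\tau$, on which the distance $d(\tau)$ to $\p\cC$ is smaller somewhere inside than at both ends. For small $\theta>0$, the function $d(\tau)-\theta\tau^2$ has an interior minimum $\tau_0$. The open balls of radius $d(\tau_0)+\theta(\tau^2-\tau_0^2)$ centered on the segment lie in $\cC$. For $\tau$ near $\tau_0$ their envelope is a smooth hypersurface of revolution with negative meridian curvature. It touches $\p\cC$ at some point $q$.

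Add a small multiple of $|X-q|^2$ to a defining function of the envelope. We get a smooth $\phi$ on a closed ball $B'$ about $q$ with $\phi(q)=0$, $D\phi\ne0$, and $\phi>0$ on $B'\setminus(\cC\cup\{q\})$. Its level set through $q$ has a negative principal curvature at $q$.

Since $(q,s)\in\cS$, there are $s_j\to s$ with $\operatorname{dist}(q,\tilde N^j_{s_j})\to0$. The minimum points of $\phi$ on $B'\setminus\operatorname{int}\tilde E^j_{s_j}$ tend to $q$. At these points a level set of $\phi$ touches $\tilde N^j_{s_j}$ from inside, so $H\le C$ and $\kappa_1\le-c$. This contradicts \eqref{resc}.
\end{proof}

\begin{lemma}\label{shrink}
A limit flow which is self-similar for $s<0$ is, for $s<0$, one of the following:
\begin{enumerate}
\item[(i)] a hyperplane $\Pi$ of multiplicity one, with a half-space inside;
\item[(ii)] a shrinking cylinder $\Sph^m\times\R^{n-m}$, $m\ge1$, of multiplicity one, with the solid cylinder inside;
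\item[(iii)] a hyperplane $\Pi$ of multiplicity two, with empty inside.
\end{enumerate}
In case \textup{(i)}, $\cS=\Pi\times\R$. In case \textup{(ii)}, $\cS_s=\emptyset$ for $s>0$. In case \textup{(iii)}, $\cS=\Pi\times\{s\le s^*\}$ for some $s^*\in[0,\infty]$.
\end{lemma}
\begin{proof}
By \eqref{mono}, $\vec H-X^\perp/2s\to0$ in $L^2$ on compact subsets of $\{s<0\}$. After a fixed dilation and along a subsequence, we may assume that this also holds in $L^2_{loc}$ on the slices $\tilde N^j_{-1}$. We may also assume that these slices converge to an integral varifold $\Gamma$ with weight $\mu_{-1}$. It satisfies $\vec H=-X^\perp/2$.

\emph{Case 1: $X^\perp=0$, so that $\Gamma$ is a stationary cone.} Then $H\to0$ in $L^2_{loc}$, and by \eqref{resc} so does $A$. For a smooth function $h$ of the tangent plane and a compactly supported field $Y$, integration by parts gives $\int_{\tilde N^j_{-1}}h\dv Y\to0$. So $h\Gamma$ has zero first variation. By approximation, the same holds for bounded Borel $h$.

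Thus the part of $\Gamma$ whose tangent planes lie in any given Borel set is a stationary integral cone. Its density at the origin is $0$ or at least $1$. It follows that only finitely many tangent planes occur. Since $X^\perp=0$, the constancy theorem shows that $\Gamma$ is a finite sum of hyperplanes through $0$ with integer multiplicities.

These hyperplanes cut $\R^{n+1}$ into convex chambers, each of which is inside or outside. Apply \eqref{limone} to thin cylinders about a disk in a face. This shows that the multiplicity of the face is at most the number of adjacent outside chambers. If the multiplicity is one, that number is one by regularity. So the two numbers always agree, and
\begin{equation}\label{chambers}
\mu_{-1}(B_1)=\sum_{\cD\text{ outside}}\cH^n(\p\cD\cap B_1).
\end{equation}

Suppose there are two distinct hyperplanes. Then some outside chamber has an edge with dihedral angle less than $\pi$. Push a small piece of this edge, within $B_1$, into the chamber along the bisector. This gives a smaller domain with less boundary area. Now translate this domain and each of the other outside chambers slightly into the corresponding open chamber. Let $G$ be $B_1$ minus the closures of the translates. Then $G\supset B_1\cap\spt\Gamma$. As the translations tend to zero, \eqref{limone} contradicts \eqref{chambers}. So there is only one hyperplane, and we have (i) or (iii).

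\emph{Case 2: $\cO_{-1}=\emptyset$.} For each ball $B'$,
$$\int_{-2}^{-1}\int_{\tilde N^j_s\cap B'}V\le\operatorname{vol}(\tilde E^j_{-2}\cap B')\to0.$$
Hence $H\to0$ in $L^1_{loc}$ for $-2<s<-1$. So $\Gamma$ is stationary, and Case 1 applies.

\emph{Case 3: $\cO_{-1}$ has a component $\cC$.} It is convex by Lemma \ref{components}. For $q\in\p\cC$, a tangent flow at $(q,-1)$ is a static tangent cone of $\Gamma$. Its inside contains the interior of the tangent cone of $\cC$. By Case 1, the point $(q,-1)$ is regular. So $\p\cC$ is a smooth convex self-shrinker of multiplicity one, and it is open and closed in $\spt\Gamma$.

A complete embedded self-shrinker with $H\ge0$ and polynomial volume growth is a hyperplane through $0$ or a cylinder $\Sph^m(\sqrt{2m})\times\R^{n-m}$ \cite[Theorem 0.17]{CM12}. This identifies $\p\cC$. The rest $\Gamma'$ of $\Gamma$ is a self-shrinking varifold supported off $\overline\cC$. For $d=\operatorname{dist}(\cdot,\cC)$ it satisfies
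$$\int\Big(\dv_{\Gamma'}Dd-\frac12\langle X,Dd\rangle\Big)e^{-|X|^2/4}\,d\Gamma'=0.$$
The bracket equals $-d/2$ in the planar case. In the cylindrical case it is at most $m/R-R/2$, where $R=d+\sqrt{2m}$. It is negative in both cases, so $\Gamma'=0$. We have (i) or (ii).

Finally, comparison with spheres confines $\cS_s$, $s>0$, to the axis in case (ii) and to $\Pi$ otherwise. In case (ii) the flow therefore vanishes. In the other cases $\vec H=0$, since it is perpendicular to $\Pi$ \cite{Br}. So for almost every $s$ the multiplicity is constant on $\Pi$, and it does not increase with $s$. In case (i), regularity prevents the plane from vanishing.
\end{proof}

The cylinders have Gaussian densities strictly between $1$ and $2$ \cite{St}. Applying Lemma \ref{shrink} to a blow-down, we see that every limit flow has entropy at most $2$. Here the entropy is the supremum of all Gaussian ratios.

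\begin{lemma}\label{single}
Let $\cC$ be the component of $\cO_{s_0}$ adjacent to a regular point of a limit flow. For $s\le s_0$ let $\cC_s$ be the component of $\cO_s$ containing $\cC$. Then $\p\cC_s$, $s\le s_0$, is a smooth mean curvature flow. Suppose that it is not flat, or that the limit flow has entropy less than $2$. Then $\cS_s=\p\cC_s$ for $s\le s_0$, and $\cS_s\subset\overline\cC$ for $s\ge s_0$.
\end{lemma}
\begin{proof}
The inside of a tangent flow at a point of $\p\cC_s$ contains a fixed open cone at all negative times. By Lemma \ref{shrink}, the point is regular.

Each compact subset of $\cC_s$ lies in $\cC_{s'}$ for $s'$ near $s$. Also $\bigcap_{s'<s}\cC_{s'}\subset\overline{\cC_s}$. Otherwise this convex set would have a point of $\p\cC_s$ in its interior, whereas every point of $\cS$ is a limit of earlier points of $\cS$. So $\cC_s$ varies continuously, and the track of $\p\cC_s$ is closed. By regularity it is a smooth flow and is open in $\cS\cap\{s\le s_0\}$.

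This track contributes at least $1$ to the Gaussian ratio at infinite scale, and more than $1$ unless it is flat. The rest of $\cS\cap\{s\le s_0\}$, if nonempty, contributes at least $1$ as well. Under either hypothesis the rest is therefore empty. The complement of $\overline\cC$ is then outside at time $s_0$, and it stays outside.
\end{proof}

\begin{lemma}\label{liouville}
If $\cS$ meets $\overline B_r\times\{r^2\}$ for all large $r$, then $\cS=\mathcal P\times\R$, where $\mathcal P$ is a union of disjoint hyperplanes.
\end{lemma}
\begin{proof}
If some point has density $2$, the flow is self-similar about it. Then Lemma \ref{shrink}(iii) applies, and the hypothesis forces $s^*=\infty$. So assume that all densities are less than $2$.

Suppose $A\ne0$ at some regular point, and take $\cC$ as in Lemma \ref{single}. The support of a blow-down is nonempty at time $1$, so it is a hyperplane at that time by Lemma \ref{shrink}. By Lemma \ref{single}, this hyperplane lies in the asymptotic cone of $\overline\cC$. Hence $\cC$ is a half-space or a slab, contrary to $A\ne0$.

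Thus $A=0$ at all regular points. This excludes cylindrical tangent flows, so every point is regular and the flow is flat and static.
\end{proof}

\begin{lemma}\label{sheet}
If $\cS=\Pi\times\{s\le s^*\}$ for a hyperplane $\Pi$, then the curvatures of $\tilde N^j$ are uniformly bounded on compact subsets of $\{s<s^*\}$.
\end{lemma}
\begin{proof}
Suppose not. By point picking, along a subsequence there are points $(q_j,s_j)$ of the tracks with the following properties. They converge to some $(q,s)$ with $s<s^*$. The curvatures $a_j=|A|(q_j,s_j)$ tend to $\infty$. Finally, $|A|\le2a_j$ within parabolic distance $1/a_j$ of $(q_j,s_j)$.

Fix $\ell>0$ with $s+\ell^2<s^*$. Call $r\in(0,\ell]$ \emph{bad} if $\tilde E^j_{s_j+r^2}$ misses $\overline B_r(q_j)$. If $r$ is not bad, then $\tilde N^j_{s_j+r^2}$ meets this ball, because $q_j\notin\tilde E^j_{s_j+r^2}$. For $s+\ell^2<s'<s^*$, the point $(q,s')$ is a limit of points of the tracks. Since the regions are nested, the supremum of the bad radii tends to $0$.

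Let $\rho_j$ be the larger of this supremum and $1/a_j$. Dilate by $1/\rho_j$ about $(q_j,s_j)$ and pass to a limit flow. It satisfies the hypothesis of Lemma \ref{liouville}, so its support is $\mathcal P\times\R$ with $0\in\mathcal P$. The nesting argument now shows that no radius in $[\rho_j/2,\rho_j]$ is bad for large $j$. Hence $\rho_j=1/a_j$. But then the sheets through the origin converge smoothly, and $|A|=1$ at the origin. This is impossible since $\mathcal P$ is flat.
\end{proof}

\section{Proof of the main theorem}

We first transfer these results to $M_t$. Let $t_0=v(x)$. By \eqref{mono} and \eqref{meas}, the localized Gaussian integral of $M_t\times\R$ with pole $X_0$ is monotone for almost every $t$, up to an error tending to zero. So it has an essential limit $\Theta(x)$ as $t\uparrow t_0$. The same two formulas show that every limit flow at $x$ has entropy at most $\Theta(x)$.

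Let $M^j_s$ and $K^j_s$ be parabolic dilations of $M_t$ and $K_t$ by $1/r_j$ about $(x,t_0)$, converging to a tangent flow. By \eqref{meas} there are numbers $\bar k_j$ such that, for every choice of $k_j\ge\bar k_j$, the flows $\tilde N^j$ centered at $X_0$ converge to the product of this tangent flow with $\R$. We take $\bar k_j$ so large that also $r_j^{-2}\sup|u_k-v|\to0$ for $k\ge\bar k_j$. Then the origin lies in the support of the limit. Its Gaussian ratios about the origin all equal $\Theta(x)$, so Lemma \ref{shrink} applies.

We shall use the following observation.
\begin{quote}
$(*)$ If the curvatures of the $N^k_t$ are bounded over a neighborhood of $y\in B$ along a subsequence, then $y$ is regular and this subsequence converges smoothly near $y$.
\end{quote}
Indeed, $V=1/|DU_k|$ is then bounded above and below. Interior estimates bound the derivatives of $A$, and hence those of $U_k$.

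By $(*)$ and the local regularity theorem, $x$ is regular if and only if $\Theta(x)=1$. In particular, Lemmas \ref{pinch} and \ref{convex} hold for $M_t$ at its regular points. At a singular point, either $1<\Theta(x)<2$ or $\Theta(x)=2$.

\begin{lemma}\label{casea}
If $1<\Theta(x)<2$, then Theorem \ref{main}\textup{(a)} holds at $x$.
\end{lemma}
\begin{proof}
All tangent flows are multiplicity one cylinders by Lemma \ref{shrink}. For a point $X$ on the track of $N^k$, let $\rho(X)$ be the supremum of the $\rho\le\rho_0$ such that $|A|\le1/\rho$ within parabolic distance $\rho$ of $X$. Here $\rho_0$ is small and fixed. We claim that $V\rho\ge c$ for $X$ near $X_0$ and large $k$.

Otherwise $V\rho\to0$ along some $X_j\to X_0$, $k_j\to\infty$. Then $\rho(X_j)\to0$ by Lemma \ref{pinch}. Form a limit flow with $r_j=\rho(X_j)$. The curvatures are bounded near the origin and the entropy is less than $2$, so the origin is regular. Moreover $H=0$ there. By Lemma \ref{single} the flow is smooth and convex for $s\le0$. By the strong maximum principle and the entropy bound, it is a single static hyperplane. Lemma \ref{shrink}(i) then gives smooth convergence to this hyperplane on all compact sets, contrary to the definition of $\rho$. This proves the claim.

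Interior estimates now give $|\na V|\le CV^2$ and $|\p_tV|\le CV^3$. Since $DU_k=-\nu/V$, the components of $D^2U_k$ are, up to sign, $A/V$, $\na V/V^2$ and $\p_tV/V^3$. These are bounded, so $v$ is $C^{1,1}$ near $x$.

The cylinders have radius greater than $1$ at time $-1$. So $v\ge t_0-r^2$ on $B_r(x)$ for small $r$, and $Dv(x)=0$. Hence $V\to\infty$ along regular points tending to $x$. Lemma \ref{convex} gives $\liminf\kappa_1/H\ge0$.
\end{proof}

\begin{lemma}\label{caseb}
If $\Theta(x)=2$, then Theorem \ref{main}\textup{(b)} holds at $x$. More precisely, if $V\ge V_0>0$ at the regular points near $x$, then $f(x,e)+f(x,-e)\ge2V_0$.
\end{lemma}
\begin{proof}
Such a $V_0$ exists by Lemma \ref{pinch}. Take any sequence $r_j\to0$ which yields a tangent flow. By Lemma \ref{shrink}, it is a double plane $e^\perp$ lasting until a time $s^*\ge0$. Lemma \ref{sheet} applies to every choice of $k_j\ge\bar k_j$, so its bounds are uniform in $k\ge\bar k_j$ for large $j$. If $s^*>0$, then $x$ is regular by $(*)$. So $s^*=0$.

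Again by $(*)$, on each compact subset of $\{s<0\}$ the set $M^j_s$ consists, for large $j$, of two smooth graphs $w_j^-<w_j^+$ over $e^\perp$. They tend smoothly to $0$, and $K^j_s$ lies between them. Their outer normals tend to $-e$ and $e$, respectively. Subtracting their equations, we find that the gap $w_j=w_j^+-w_j^-$ satisfies
\begin{equation}\label{gap}
\p_sw_j=a_j^{\alpha\beta}D_{\alpha\beta}w_j+b_j^\alpha D_\alpha w_j+c_jw_j-r_jg_j.
\end{equation}
Here $a_j^{\alpha\beta}\to\de^{\alpha\beta}$, $b_j,c_j\to0$ and $g_j\to g:=f(x,e)+f(x,-e)$, all locally smoothly. If $V^\pm$ are the speeds of the two sheets before dilation, then also
\begin{equation}\label{rate}
-\p_sw_j=(1+o(1))\,r_j(V^++V^-)\ge(2V_0-o(1))\,r_j.
\end{equation}

To normalize the gap, put
$$\omega(r)=r^{-n}\operatorname{vol}\big(K_{t_0-r^2}\cap B_r(x)\big).$$
Since every tangent flow is a double plane, $\omega(r)\to0$ as $r\to0$. By \eqref{rate}, $\omega(r_j)\ge cr_j$. So along a subsequence $r_j/\omega(r_j)\to\beta\in[0,\infty)$.

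The functions $w_j/\omega(r_j)$ are positive, and their infima over $B_{1/2}\times\{-1\}$ are bounded. By the Harnack inequality for \eqref{gap}, they are locally bounded for $s<-1$. They decrease in $s$, so they are locally bounded for all $s<0$. A subsequence converges smoothly on $e^\perp\times(-\infty,0)$ to a function $w\ge0$ with
\begin{equation}\label{limgap}
\p_sw=\De w-\beta g,\qquad \p_sw\le-2\beta V_0,\qquad\int_{B_1}w(\cdot,-1)=1.
\end{equation}

If $\beta=0$, then $w$ is a positive ancient solution of the heat equation. The Li-Yau inequality \cite{LY} gives $\p_sw\ge-\frac{n-1}{2(s-s_0)}w$ for every $s_0<s$, so $\p_sw\ge0$. Hence $w$ is static and harmonic, and so it is constant. It follows that $\omega(r_j/2)/\omega(r_j)\to2$.

Since the sequence $r_j$ was arbitrary, there are $r_0,\beta_0>0$ such that
$$r<r_0\quad\text{and}\quad r/\omega(r)<\beta_0\qquad\Longrightarrow\qquad\omega(r/2)\ge\omega(r).$$
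If the hypothesis of this implication held for some $r$, it would hold for $r/2$ as well. Then $\omega(2^{-i}r)\ge\omega(r)>0$ for all $i$, contrary to $\omega\to0$. So in fact $\beta\ge\beta_0$ for every sequence.

Now \eqref{limgap} gives $\De w\le\beta(g-2V_0)$. The Laplacian of a nonnegative function on $\R^{n-1}$ cannot be bounded above by a negative constant. Therefore $g\ge2V_0$.

Since $\beta>0$, the functions $w_j/r_j$ converge smoothly. By \eqref{rate}, the speed is bounded on $M_{t_0-r^2}\cap B_r(x)$ as $r\to0$, and by Lemma \ref{pinch} so is $|A|$. Moreover the two sheets are at most $Cr^2$ apart, and $x$ lies between them. So in normal coordinates $K_{t_0-r^2}\cap B_r(x)$ lies within $Cr^2$ of a hyperplane $\Pi_r$ through the origin. The sets $K_t$ are nested, so the angle between $\Pi_r$ and $\Pi_{r'}$ is at most $Cr$ for $r/2\le r'\le r$. Hence $\Pi_r$ converges, and the tangent flow is unique.

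Finally, along each of the directions $\pm e$ the function $v$ drops by $r^2$ within distance $Cr^2$ of $x$. So $v$ is not differentiable at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{pinch}, \ref{casea} and \ref{caseb}, only the converse remains. Assume \eqref{crit}, and choose $h_0$ with
$$-f(x,e)<h_0<f(x,-e).$$
Take coordinates $(y,h)\in\R^{n-1}\times\R$ centered at $x$ and orthonormal there, with $\p_h=e$ at $x$. Choose them so that $\{h=0\}$ has mean curvature $h_0$ at $x$ with respect to $e$. For $\rho>0$ and $\eta\ge0$, consider the immersions of the sphere $\{|y|^2+h^2=R^2\}$ given by
$$F_\eta(y,h)=\big(y,\rho(|y|^2+\eta)h\big).$$
They are embeddings for $\eta>0$. For $\eta=0$ the only double point is $x$, where the two poles touch.

We check that $H+f>0$ on $F_0$ for suitable $R$ and $\rho$. Its image consists of the graphs of $\pm\rho\,\gamma(|y|)$, where $\gamma(r)=r^2\sqrt{R^2-r^2}$. The Hessian of $\gamma(|y|)$ is bounded above, so the Euclidean principal curvatures are at least $-C_R\rho$. Near $r=R$ we have $-\gamma''\ge c_R|\gamma'|^3$. So for fixed $\theta>0$, the meridian curvature tends to $\infty$ as $\rho\to0$, uniformly on the set where the slope is at least $\theta$.

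The Riemannian mean curvature is the sum of two terms. One is a trace of the Euclidean second fundamental form against a uniformly positive matrix. The other is a continuous function of position and normal, equal to $\pm h_0$ at $(x,\pm e)$. Choose $R$ and $\theta$ small, and then $\rho$ small. Then $H+f>0$ on $F_0$, and hence on all nearby immersions.

Let $\xi$ range over a small closed ball about $\xi_0=(x,e)$ in the unit tangent bundle. Choose diffeomorphisms $\Psi_\xi$, smooth in $\xi$ with $\Psi_{\xi_0}=\mathrm{id}$, which carry the cooriented hyperplane $\xi_0^\perp$ to $\xi^\perp$. The immersions $\Psi_\xi\circ F_\eta$ evolve smoothly by \eqref{flow} on a common time interval, with $V\ge c$, and depend continuously on $(\xi,\eta)$.

For a short time, no self-contact can occur except between the two sheets near the poles. The gap between these sheets is a strictly convex function there. Its initial minimum is $O(\eta)$, and it decreases at a definite rate. So for small $\eta>0$ the first self-contact occurs at a time $O(\eta)$ and at a single point. The position and normal of this contact depend continuously on $\xi$, and they tend to $\xi$ uniformly as $\eta\to0$. By Brouwer's theorem they equal $\xi_0$ for some $\xi$.

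Until that time, the flow is the one generated by the domain which $\Psi_\xi\circ F_\eta$ bounds. Its tangent flow at $x$ is $e^\perp$ with multiplicity two, so $x$ is a collision.
\end{proof}

We record what the theorem says for three classes of forcing terms.

(i) If $f$ is odd in $\nu$, every singularity has convex type. This includes mean curvature flow and its versions with a density or a drift.

(ii) For the prescribed mean curvature flow $V=H-h(x)$, every singular point with $h(x)\ge0$ has convex type. Every point with $h(x)<0$ is a collision for some flow.

(iii) For null mean curvature flow in an initial data set $(\Si,\sigma,\mathsf k)$, we have $f=\tr\mathsf k-\mathsf k(\nu,\nu)$. Every singularity has convex type or is a collision. The hyperplanes along which collisions can occur are exactly those on which $\mathsf k$ has positive trace.

In general, Theorem \ref{main} gives the following characterization.

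\begin{corollary}\label{cor}
For a smooth function $f$ on the unit tangent bundle of $\Si$, the following are equivalent.
\begin{enumerate}
\item $f(x,\nu)+f(x,-\nu)\le0$ for every unit tangent vector $(x,\nu)$.
\item All singularities of all monotone flows have convex type.
\item All singularities of the flows generated by compact smooth domains with $H+f>0$ on the boundary have convex type.
\item Every continuous viscosity solution of \eqref{arr} is $C^1$.
\item Every continuous viscosity solution of \eqref{arr} is locally $C^{1,1}$.
\end{enumerate}
\end{corollary}

\end{document}
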